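# The Tate conjecture for varieties with $h^{2,0}=1$ and moving periods, in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety in characteristic zero with $h^{2,0}=1$, and suppose that $X$ belongs to a family in which the Hodge structure on $H^2$ is not constant. We prove that every good reduction of $X$, at every prime, satisfies the Tate conjecture for divisors. As one consequence, the Birch and Swinnerton-Dyer conjecture holds for all elliptic curves of height one over global function fields of genus one. The proof continues divisor classes $p$-adic analytically through a family, including the part where the family has bad reduction.

## 1. Introduction

A *Tate class* in an $\ell$-adic Galois representation is a vector fixed by an open subgroup. Let $X_0$ be a smooth projective geometrically connected variety over a finitely generated field $k_0$. The *Tate conjecture for divisors* says that, for every $\ell\ne\operatorname{char}k_0$, divisors on $X_{0,\bar k_0}$ span the Tate classes in $H^2(X_{0,\bar k_0},\mathbb Q_\ell(1))$. This statement is unchanged by finitely generated extensions of $k_0$.

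**Definition.** A connected smooth projective complex variety has *moving periods* if it is a fibre of a smooth projective morphism $f$, over a smooth connected variety, such that $R^2f_*\mathbb Q$ is a direct sum of variations of Hodge structure, each with $h^{2,0}=1$ and non-constant period map. A variety over a field of characteristic zero has moving periods if some model over a finitely generated subfield has them under some complex embedding.

When $h^{2,0}=1$, this asks only that the Hodge structure on $H^2$ move in some family.

**Theorem A.** *Let $X_0$ be a smooth projective variety over a finitely generated field of characteristic $p>0$. Suppose that, after an extension of the ground field, $X_0$ is the closed fibre of a smooth proper algebraic space over a local domain of characteristic zero whose generic fibre has moving periods. Then the Tate conjecture for divisors holds for $X_0$.*

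There is no condition on $p$, on ramification, on a polarization, or on the Hodge numbers of $X_0$. The family in which the periods move need not have any other fibre with good reduction.

**Corollary B.** *The following hold in every positive characteristic, over finitely generated fields.*

1. *Let $\mathcal X\to M$ be smooth and projective with geometrically connected fibres, where $M$ is smooth, connected and of finite type over $\mathbb Z$. Suppose the complex fibres have $h^{2,0}=1$ and the period map of $H^2$ is not locally constant. Then every fibre satisfies the Tate conjecture for divisors.*
2. *Every elliptic curve of height one over a global function field of genus one satisfies the full Birch and Swinnerton-Dyer conjecture.*
3. *Let $E$ be an elliptic curve. On its symmetric square $E^{(2)}$ put $\mathcal M=\mathcal O(3D_0-G_0)$, where $D_0=O+E$ and $G_0$ is the fibre of the sum map over $O$. Suppose a double cover $y^2+ay=b$, with $a\in H^0(\mathcal M)$ and $b\in H^0(\mathcal M^2)$, has at most rational double points geometrically. Then its smooth models satisfy the Tate conjecture.*
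4. *Every smooth projective reduction of a projective hyperkähler variety with $b_2\ge4$ satisfies the Tate conjecture for divisors.*

### Previous results

In characteristic zero, the surfaces in (3) are the surfaces with $p_g=q=1$ and $K^2=2$. Lewis and Lyons [LL] proved the Tate conjecture for those with $K$ ample, and noted that it was unknown for their reductions. Moonen [Mo] proved the conjecture in characteristic zero for all varieties with $h^{2,0}=1$ and moving periods. Theorem A is the counterpart of his theorem at all primes.

In characteristic $p$, the case of K3 surfaces is due to Artin–Swinnerton-Dyer, Nygaard–Ogus, Maulik, Charles, Madapusi Pera, Kim–Madapusi Pera and Ito–Ito–Koshikawa. The best general results were the following.

* Hamacher, Yang and Zhao [HYZ] proved (1) for $p\gg0$, with an ineffective bound depending on the family.
* Guo and Yang [GY] treated families of surfaces with rational double points for $p\ge5$. Among their hypotheses, the discriminant must be generically reduced modulo $p$, and the Kodaira–Spencer map must have rank at least two. They obtained (2) for $p\ge11$, and for $p=5,7$ with three exceptional cases. They observed that their criterion applies to the family in (3) outside an undetermined finite set of primes.
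* Cases of (4) were known under restrictions on $p$ and on the lifting; see [Ch] and [FHL].

Theorem A says nothing about varieties whose periods cannot move, or about varieties that do not lift.

### Method

Following Madapusi Pera [MP1], one wants to turn special endomorphisms of a Kuga–Satake abelian variety into divisors. The method of [MP1, HYZ] lifts each endomorphism to characteristic zero within the family and applies the Lefschetz $(1,1)$ theorem. At an arbitrary prime, no such lift is known to exist nearby. We search for one along a whole $p$-adic analytic curve.

In §2 we attach to each smooth projective variety $X$ over a complete algebraically closed $p$-adic field a $\mathbb Q$-subspace $P(X)\subset H^2_{\rm dR}(X)$. When $X$ has good reduction, it is spanned by the divisor classes of the reduction. There are then three new steps.

* A horizontal section that lies in $P$ at one point lies in $P$ everywhere, whatever the reduction of the fibres (§3). This is an analogue of Morrow's variational Tate theorem [Mor].
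* For abelian schemes, such a section can be continued as long as its image in $H^2(\mathcal O)$ stays bounded (§4).
* When $h^{2,0}=1$, that image is a single analytic function. Either it has a zero, which produces a Hodge class, or the section continues along every path. In both cases we obtain enough divisors (§5).

Twisted Jacobian fibrations were used for the Tate conjecture in [ASD]. Projectivity of a reduction was used to prove properness of a rigid moduli space in [Li]. The use of extra Hodge classes to control Kuga–Satake correspondences goes back to [An], and appears in [LL, Mo, GY].

### Conventions

In §§2–5, $K$ is a complete algebraically closed extension of $\mathbb Q_p$ with residue field $k$, and $\lambda\ne p$ is a fixed odd prime. Cohomology of a rigid space is taken in the analytic topology of its adic space, unless stated otherwise. The words "open", "compact" and "path" refer to the Berkovich space. The closed polydisc of dimension $r$ and radius $R$ is $\mathbb B^r_R$.

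## 2. The space $P(X)$

Let $X$ be a smooth quasi-compact separated rigid space over $K$. The local formula $\exp(b)=\exp(p^nb)\otimes p^{-n}$, for $n\gg0$, gives an exact sequence
$$0\to\mathcal O\xrightarrow{\exp}\mathcal O^\times[1/p]\to\mathcal Q\to0,$$
which defines $\mathcal Q$. This form of the exponential sequence is taken from [He, §2]. It gives an exact sequence
$$H^1(X,\mathcal O)\to \operatorname{Pic}(X)[\tfrac1p]\to H^1(X,\mathcal Q)\xrightarrow{o}H^2(X,\mathcal O)\xrightarrow{\exp}H^2(X,\mathcal O^\times)[\tfrac1p].\tag{2.1}$$

The pair $(\mathrm{id},d\log)$ maps the complex $[\mathcal O\to\mathcal O^\times[1/p]]$ to the de Rham complex. We obtain
$$c:H^1(X,\mathcal Q)\to H^2_{\rm dR}(X/K).$$
If a class is given by units $g_{ij}$ whose coboundary $\delta g$ is close to $1$, its image is represented, up to signs, by $(\log\delta g,\,d\log g)$. We choose signs so that $c$ extends the first Chern class and $o$ is $c$ followed by the projection $H^2_{\rm dR}\to H^2(\mathcal O)$. We write $o$ for this projection too.

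For $X$ smooth and projective, put
$$P(X)=c\big(H^1(X,\mathcal Q)_{\mathbb Q}\big).$$
By (2.1) and GAGA,
$$P(X)\cap\ker o=\operatorname{NS}(X)_{\mathbb Q}.\tag{2.2}$$

The same construction on the étale site gives the same group $H^1(X,\mathcal Q)$, by Hilbert's Theorem 90 and the five lemma. On that site, multiplication by $\lambda^n$ on $\mathcal Q$ is surjective with kernel $\mu_{\lambda^n}$. Hence there is a class
$$c_\lambda:H^1(X,\mathcal Q)\to\varprojlim H^2_{\text{ét}}(X,\mu_{\lambda^n}),$$
whose kernel consists of the elements divisible by every power of $\lambda$.

**Lemma 2.1.** *Let $X$ be connected and projective. Suppose it has a smooth proper formal model $\mathfrak X$, defined over a complete discrete valuation ring in $\mathcal O_K$ with residue field $k$. Then $P(X)$ is the image of $\operatorname{NS}(\mathfrak X_k)_{\mathbb Q}$ under the crystalline Chern class and the Berthelot–Ogus isomorphism.*

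*Proof.* Let $\mathrm{sp}:X\to\mathfrak X$ be the specialization map. Line bundles on the generic fibre of a smooth formal scheme extend to it [Lü, Lemma 6.2.4], so $R^1\mathrm{sp}_*\mathcal O^\times=0$. Also $R^i\mathrm{sp}_*\mathcal O=0$ for $i>0$. Hence $R^1\mathrm{sp}_*\mathcal Q=0$.

On the generic fibre of a formal affine open, the supremum norm is multiplicative, so every unit is a constant times an integral unit. Thus $\mathrm{sp}_*\mathcal Q$ is an extension of the constant sheaf $|K^\times|$ by $\mathcal O^\times_{\mathfrak X/p^2}[1/p]$. The constant sheaf is flasque. Therefore $\operatorname{Pic}(\mathfrak X/p^2)[1/p]$ surjects onto $H^1(X,\mathcal Q)$.

On this Picard group, the Čech formula for $c$ is the formula for the crystalline Chern class. The kernel of $\mathcal O^\times_{\mathfrak X/p^2}\to\mathcal O^\times_{\mathfrak X_k}$ is $p$-power torsion, so
$$\operatorname{Pic}(\mathfrak X/p^2)[1/p]=\operatorname{Pic}(\mathfrak X_k)[1/p].$$
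The same equality holds over the discrete valuation ring. Finally, the Berthelot–Ogus isomorphism respects Chern classes [BO, §§2–3]. ∎

**Lemma 2.2.** *Let $Y\to C$ be smooth and projective over a smooth curve, and let $u\in C(K)$. Every class in $H^1(Y_u,\mathcal Q)$ extends to $Y_U$ for some closed disc $U$ around $u$.*

*Proof.* A unit that equals $1$ on $Y_u$ is an exponential near each point of $Y_u$. So $\mathcal Q_Y$ restricts to $\mathcal Q_{Y_u}$. The adic space $Y_u$ is the intersection of the quasi-compact spaces $Y_U$, and cohomology of spectral spaces commutes with this limit. ∎

An $\mathcal O^\times$-gerbe is trivial exactly when it carries a twisted line bundle. Less is enough.

**Lemma 2.3.** *Let $X$ be smooth and connected, with an $\mathcal O^\times$-gerbe $\mathcal G$. Let $q:Z\to X$ be proper, and let $\mathcal F$ be a $q^*\mathcal G$-twisted coherent sheaf. Suppose that over some nonempty open subset of $X$, the map $q$ is an isomorphism and $\mathcal F$ is invertible. Then $\mathcal G$ is trivial.*

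*Proof.* The twisted sheaf $q_*\mathcal F$ is coherent by Kiehl's theorem. Its generic rank is locally constant on $X$, hence equal to one. The local rings of $X$ are factorial, so its double dual is a twisted line bundle. ∎

## 3. A compactness theorem

Let $C$ be a smooth connected algebraic curve over $K$. Let $f:Y\to C$ be smooth and projective with connected fibres of dimension $d\ge2$. Write $\mathcal H=R^2f_*\Omega^\bullet_{Y/C}$, with its Gauss–Manin connection.

This connection is trivial on a small disc around each $K$-point. A horizontal section on a connected smooth space is determined by one value.

Call $f$ *prepared* if it has the following properties.

* **(P1)** $R^2f_*\mathcal O$ is free. We fix a basis $e_1,\dots,e_r$.
* **(P2)** $\operatorname{Pic}(Y)$ spans $\operatorname{NS}(Y_u)_{\mathbb Q}$ for all but countably many $u\in C(K)$.
* **(P3)** A blow-up $\tilde Y$ of $Y$ along disjoint sections has a flat projective $C$-morphism $\pi:\tilde Y\to\mathbf P=\mathbb P^{d-1}_C$ whose fibres are geometrically integral curves. Moreover, $\pi$ has a section $\sigma$ in its smooth locus.

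**Lemma 3.1.** *The family becomes prepared on an étale neighbourhood of any given point $u\in C(K)$.*

*Proof.* Property (P1) is clear. Monodromy acts on the rational Néron–Severi space of the geometric generic fibre through a finite quotient of $\pi_1(C)$, and the Picard number jumps at only countably many points. This gives (P2).

For (P3), embed $Y_u$ in a projective space. On an integral projective variety of dimension at least two, the forms of degree $m$ that fail to cut out an irreducible, generically reduced divisor have codimension at least $m-1$ [Ben]. Apply this successively, noting that generically reduced complete intersections in $Y_u$ are reduced. It follows that the $(d-1)$-tuples of forms that fail to cut out an integral curve have codimension at least $m-1$.

Take $m>d$ and a general $d$-dimensional space of forms. Its hyperplanes vary in a family of dimension $d-1$, so every one of them cuts out an integral curve. Its base locus is finite and reduced. These conditions persist near $u$. Split the base locus by an étale cover and blow it up. Any exceptional divisor gives $\sigma$. ∎

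The following theorem extends the germ of a class until its image in $H^2(\mathcal O)$ reaches a prescribed size.

**Theorem 3.2.** *Let $f$ be prepared, $U\subset C^{\rm an}$ a connected affinoid domain, and $U_0\subset U$ a closed disc. Let $\xi$ be a horizontal section of $\mathcal H$ on $U_0$ with $\xi(u_0)\in P(Y_{u_0})$ for some $u_0\in U_0(K)$.*

*For arbitrarily large $R$ there exist a smooth connected affinoid curve $\Gamma$, a non-constant map $\phi:\Gamma\to U$, a horizontal section $\alpha$ of $\phi^*\mathcal H$, and a section $\alpha_\lambda$ of $\phi^*R^2f_*\mathbb Q_\lambda(1)$, such that:*

* **(a)** *the map $(\phi,o(\alpha)):\Gamma\to U\times\mathbb B^r_R$ is finite;*
* **(b)** *for each $\gamma\in\Gamma(K)$, some $a\in H^1(Y_{\phi(\gamma)},\mathcal Q)_{\mathbb Q}$ has $c(a)=\alpha(\gamma)$ and $c_\lambda(a)=\alpha_\lambda(\gamma)$;*
* **(c)** *$\alpha(\gamma_0)=\xi(\phi(\gamma_0))$ for some $\gamma_0\in\Gamma(K)$ above $U_0$.*

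*Proof.* **Step 1: a family of gerbes.** Put $S=U\times\mathbb B^r_1$, with coordinates $z_1,\dots,z_r$ on the second factor. For a large integer $n$, put
$$\beta=p^n\sum_\mu z_\mu e_\mu\in H^2(Y_S,\mathcal O).$$
The Leray spectral sequence gives
$$H^2(Y_U,\mathcal O)=H^2(\tilde Y_U,\mathcal O)=H^1(\mathbf P_U,R^1\pi_*\mathcal O).$$
Let $\mathbf P_i$ be the standard affinoid cover of $\mathbf P_U$, with preimages $\tilde Y_i$. Represent $e_\mu$ by a cocycle $b^\mu_{ij}\in H^1(\tilde Y_{ij},\mathcal O)$.

Since $\mathcal O=(p^2\mathcal O^+)[1/p]$, for large $n$ the classes $p^nb^\mu_{ij}$ lift to a cocycle with values in the groups $H^1(\tilde Y_{ij},p^2\mathcal O^+)$. Using these lifts, define line bundles
$$N_{ij}=\exp\Big(\sum_\mu z_\mu p^nb^\mu_{ij}\Big)\quad\text{on }\tilde Y_{ij}\times\mathbb B^r_1.$$
They are trivial at $z=0$, additive in $z$, and of degree zero on the fibres of $\pi$. Rigidify them along $\sigma$, after tensoring with line bundles from the base.

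There are then unique rigidified isomorphisms $N_{ij}\otimes N_{jk}\cong N_{ik}$. These data define a gerbe $\mathcal G$ on $\tilde Y_S$. A $\mathcal G$-twisted sheaf consists of sheaves $F_i$ with compatible isomorphisms $F_i\cong N_{ij}\otimes F_j$.

The class of $\mathcal G$ in $H^2(\tilde Y_S,\mathcal O^\times)[1/p]$ is $\exp\beta$, with a suitable sign convention. Indeed, for $\mathcal A=\mathcal O$, $\mathcal O^\times$ or $\mathcal O^\times[1/p]$, the section $\sigma$ splits $\pi_*\mathcal A$ off from $R\pi_*\mathcal A$. The resulting maps $H^1(\mathbf P_S,R^1\pi_*\mathcal A)\to H^2(\tilde Y_S,\mathcal A)$ commute with $\exp$.

**Step 2: a twisted Jacobian with projective reduction.** Let $\bar J\to\mathbf P$ be the compactified Jacobian of $\pi$. It parametrizes torsion-free sheaves of rank one and degree zero on the fibres, rigidified along $\sigma$. It is projective and has a universal sheaf, which is invertible on the smooth locus of $\pi$ [AK].

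Tensoring with $N_{ij}$ gives automorphisms $\theta_{ij}$ of $\bar J|_{\mathbf P_{ij}}\times\mathbb B^r_1$. They satisfy the cocycle condition, so they glue the spaces $\bar J|_{\mathbf P_i}\times\mathbb B^r_1$ to a rigid space $T\to\mathbf P_S$. The universal sheaves glue to a $\mathcal G$-twisted sheaf $\mathcal F$ on $\tilde Y_S\times_{\mathbf P_S}T$.

Suppose $\mathcal G$ is trivial above $s\in S(K)$. Take a twisted line bundle there, and tensor it with a power of $\mathcal O(\sigma)$ to make its fibre degree zero. It then defines a section of $T_s\to\mathbf P_s$.

Choose a flat projective model of $\bar J_U$ over $\mathbb P^{d-1}_{\mathcal O^+(U)}$ and complete it $p$-adically. We claim that for large $n$ the $\theta_{ij}$ extend to this model and are the identity modulo $p$.

Increasing $n$ amounts to rescaling $z$, and $\theta_{ij}$ is the identity at $z=0$. By quasi-compactness, for small $z$ it preserves the generic fibre of each member $\operatorname{Spf}\mathcal R$ of a finite affine cover over $\mathbf P_{ij}$. It sends each of finitely many topological generators $t$ of $\mathcal R$ to a convergent series $t+\sum_{|\nu|>0}t_\nu z^\nu$. After further rescaling, these series lie in $t+p\mathcal R\langle z\rangle$. This proves the claim.

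Fix such an $n$. Gluing gives a formal model $\mathfrak T$ of $T$ over $\mathfrak S=\operatorname{Spf}\mathcal O^+(U)\langle z\rangle$. Its reduction modulo $p$ is untwisted, hence projective over $\mathfrak S/p$.

**Step 3: Hilbert spaces.** The Hilbert functor of $\mathfrak T/p^m$ over $\mathfrak S/p^m$ is an algebraic space locally of finite presentation [Ar1, §6]. For $m=1$ it is a countable disjoint union of projective schemes. For general $m$ it is a nilpotent thickening of that union, hence a disjoint union of proper schemes. These schemes are compatible as $m$ varies.

Taking limits and generic fibres gives countably many rigid spaces proper over $S$ [Te1], each carrying a flat family of closed subspaces of $T$. Every closed subspace of a fibre $T_s$, with $s\in S(K)$, occurs in one of them: take its flat closure over $\mathcal O_K$.

By Lemma 2.2, after shrinking $U_0$ we have $\xi=c(a)$ with $a\in H^1(Y_{U_0},\mathcal Q)_{\mathbb Q}$. By (2.1), $\exp o(a)$ vanishes rationally. Let $N$ be a sufficiently divisible positive integer. Then
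$$u\mapsto s_u=\big(u,\;Np^{-n}o(\xi)(u)\big)$$
maps $U_0$ into $S$. By additivity in $z$, the gerbe $\mathcal G$ is trivial along this map.

For each $u\in U_0(K)$ we therefore get a section of $T_{s_u}\to\mathbf P_{s_u}$, and so a point $h_u$ of one of the Hilbert spaces. Some irreducible component contains $h_u$ for uncountably many $u$. Let $H$ be a resolution of singularities of that reduced component [Te2]. Then $H$ is smooth, connected and proper over $S$.

**Step 4: a class over all of $H$.** Let $Z\subset T_H$ be the universal subspace. At a point above one of the $h_u$, the map $Z\to\mathbf P_H$ is an isomorphism on the fibre. By properness and flatness, it is an isomorphism over a nonempty open subset of $H$.

Apply Lemma 2.3 to $\tilde Y_H\times_{\mathbf P_H}Z\to\tilde Y_H$ and the pullback of $\mathcal F$. We find that $\mathcal G$ is trivial on $\tilde Y_H$. The same lemma shows that $H^2(Y_H,\mathcal O^\times)\to H^2(\tilde Y_H,\mathcal O^\times)$ is injective. So $\exp\beta$ vanishes on $Y_H$, and (2.1) gives
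$$a'\in H^1(Y_H,\mathcal Q)_{\mathbb Q}\quad\text{with}\quad o(a')=\beta/N.$$

Among our uncountably many $u$, choose one that is not exceptional for (P2), and choose $h\in H(K)$ above $h_u$. By (2.2), the difference $c(a')(h)-\xi(u)$ lies in $\operatorname{NS}(Y_u)_{\mathbb Q}$. After changing $a'$ by an element of $\operatorname{Pic}(Y)_{\mathbb Q}$, we may assume that this difference is zero.

**Step 5: Stein factorization.** Put $\Gamma=\operatorname{Sp}\mathcal O(H)$. It is normal, connected and finite over $S$, and $H\to\Gamma$ is surjective. Let $\phi$ be its projection to $U$. This map is non-constant by the choice of $H$.

The class $c(a')$ gives a horizontal section of the pullback of $\mathcal H$ to $H$, with image $p^nz/N$ under $o$. Horizontality implies that each $dz_\mu$ lies in the image of the pullback of $\Omega^1_U$. Thus $H\to S$ has differential of rank at most one everywhere. Since the characteristic is zero, $\Gamma$ has dimension one. Being normal, it is smooth.

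By the projection formula, $c(a')$ descends to a section $\alpha$ of $\phi^*\mathcal H$. It is horizontal because $H\to\Gamma$ is generically smooth. Any $\Gamma$-map from $H$ to a finite étale cover of $\Gamma$ factors through $\Gamma$, because that cover is affinoid. So $c_\lambda(a')$ also descends, giving $\alpha_\lambda$.

Properties (a)–(c) hold with $R=|p^n/N|$, which can be made arbitrarily large. ∎

**Corollary 3.3 (identity principle).** *Let $f$ be prepared, and let $\xi$ be a horizontal section of $\mathcal H$ on a connected open set $\Omega\subset C^{\rm an}$. If $\xi(u)\in P(Y_u)$ for one $u\in\Omega(K)$, then this holds for all $u\in\Omega(K)$.*

*Proof.* It suffices to prove this on a connected affinoid $U$. Apply Theorem 3.2 with $R>\sup_U|o(\xi)|$. By (c), $\alpha=\phi^*\xi$. The finite map in (a) therefore lands in the graph of $o(\xi)$. So $\phi$ is finite, hence surjective. Now apply (b). ∎

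Let $\mathcal P_Y$ be the sheaf on $C^{\rm an}$ of horizontal sections whose value at each $K$-point $u$ lies in $P(Y_u)$. By Lemma 2.2, its stalk at $u$ is $P(Y_u)$.

## 4. Continuation for abelian schemes

The continuation in Theorem 3.2 may be multivalued. For abelian schemes, a level structure prevents this locally.

**Lemma 4.1.** *Let $A$ be an abelian variety over $K$, and let $a\in H^1(A,\mathcal Q)_{\mathbb Q}$. If $c_\lambda(a)=0$, then $c(a)=0$.*

*Proof.* We may replace $a$ by nonzero multiples. So assume that $a\in H^1(A,\mathcal Q)$ and that $a$ is divisible by every power of $\lambda$. In this proof, points take values in arbitrary complete algebraically closed extensions of $K$.

For any class $a'$, put $\varphi_{a'}(x)=t_x^*a'-a'$. Translations act trivially on de Rham cohomology. Hence, by (2.1), $\varphi_{a'}(x)$ comes from $\operatorname{Pic}^0[1/p]$, and so is translation invariant. It follows that $\varphi_{a'}$ is a homomorphism. Writing $a=\lambda^na'$ shows that $\varphi_a$ kills $A[\lambda^\infty]$.

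Exponentiating small Čech cocycles identifies a small closed ball in $H^1(A,\mathcal O)$ with an affinoid subgroup $D\subset A^\vee$, because the resulting homomorphism has the identity as its differential. By (2.1), a point of $A^\vee$ has trivial class in $H^1(\mathcal Q)$ exactly when it lies in
$$\hat D=\bigcup_n[p^n]^{-1}D.$$
Each set in this union lies in the interior of the next. So every compact subset of $\hat D$ lies in one of them.

Let $m$ be the addition map, and put $b=m^*a-p_1^*a-p_2^*a$ on $A\times A$. Then $o(b)\in H^1(\mathcal O)\otimes H^1(\mathcal O)$. For a finite affinoid cover $(A_i)$ of $A$, this class vanishes on each $A_i\times A$. After multiplying $a$ by a power of $p$, the restriction of $b$ to $A_i\times A$ therefore comes from a line bundle $M_i$. It defines a map $s_i:A_i\to A^\vee$ lifting $\varphi_a$.

The maps
$$s_i(x)-s_j(x)\qquad\text{and}\qquad s_i(x)+s_j(y)-s_k(x+y)$$
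have compact domains and take values in $\hat D$. After multiplying $a$ by a further power of $p$, they take values in $D$. The $s_i$ then define a homomorphism from the points of $A$ to the points of $A^\vee$ modulo $D$.

Its kernel is given by the compact set $E=\bigcup_i s_i^{-1}(D)$. This set contains $A[\lambda^\infty]$, since the image of such a point is killed both by a power of $\lambda$ and by a power of $p$.

We claim that $E=A^{\rm an}$. Raynaud uniformization ([BL], [Be1, §6.5]) gives a continuous map $\tau$ from $A^{\rm an}$ onto a real torus. On points it is a homomorphism. Its kernel $G_0$ is the generic fibre of a smooth formal group scheme with semi-abelian special fibre $G_k$.

The $\lambda$-power torsion of $G_k$ is Zariski dense and lifts to $G_0$. So $E$ meets the preimage of every nonempty open subset of $G_k$. These preimages are compact, and their intersection is the unique point $\eta$ above the generic point of $G_k$. Hence $\eta\in E$. After a field extension, every point of $G_0$ is a difference of two points above $\eta$. Thus $G_0\subset E$, and $E$ is a union of fibres of $\tau$. Finally, $\tau(E)$ is closed and contains all $\lambda$-power torsion of the real torus. This proves the claim.

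So each $s_i$ maps into $D$. Up to a line bundle from $A_i$, the bundle $M_i$ is therefore an exponential. Hence $b$ has zero image in $H^0(A,R^1p_{1*}\mathcal Q)$.

The map $\exp$ is injective on $R^1p_{1*}\mathcal O$, because $D$ is torsion-free. So $p_{1*}\mathcal Q=\mathcal Q$, and the Leray sequence shows that $b$ is a pullback under $p_1$. Its restriction to $A\times0$ is zero, so $b=0$. Restricting to the diagonal gives
$$0=[2]^*c(a)-2c(a)=2c(a).\qquad∎$$

Call an open subset of $C^{\rm an}$ a *tree* if any two of its points are joined by a unique arc in it. Trees form a basis of the topology. Inside a tree, connected subsets are arcwise connected, and the intersection of two connected subsets is connected [Be1, Ch. 4].

**Proposition 4.2.** *Let $B\to C$ be a prepared abelian scheme with constant $\lambda$-torsion. Let $\Omega\subset\Delta$ be trees, let $\xi\in\mathcal P_B(\Omega)$, and let $x\in\Delta$ lie in the closure of $\Omega$. Suppose that $x$ is a $K$-point or that $o(\xi)$ is bounded on $\Omega$. Then $\xi$ extends as a section of $\mathcal P_B$ across a neighbourhood of $x$.*

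*Proof.* It suffices to find a horizontal section on a connected open neighbourhood $\Delta_1\subset\Delta$ of $x$ that agrees with $\xi$ at one $K$-point. The two then agree on the connected set $\Omega\cap\Delta_1$, and Corollary 3.3 applies. If $x$ is a $K$-point, local triviality of the connection gives such a section.

Otherwise, choose a connected affinoid neighbourhood $U\subset\Delta$ of $x$. Intersecting $\Omega$ with a small tree around $x$, we may assume that $\Omega\subset U$. Apply Theorem 3.2 to a disc in $\Omega$, with $R>\sup_\Omega|o(\xi)|$.

Let $\Omega'$ be the component of $\phi^{-1}(\Omega)$ containing $\gamma_0$. On it, $\alpha=\phi^*\xi$. By (a), $\Omega'$ is finite over the graph of $o(\xi)$, so it surjects onto $\Omega$. Since $\Gamma$ is compact, some point $y$ in the closure of $\Omega'$ lies above $x$.

We have $|o(\alpha)(y)|<R$. By (a), $y$ lies in the relative interior of $\Gamma$ over $U$. It is also isolated in its fibre, so $\phi$ is finite at $y$ [Be2, §3.1]. The map $\phi$ ramifies at only finitely many $K$-points. Hence it restricts to a finite étale map $\Gamma_1\to\Delta_1$ between connected open neighbourhoods of $y$ and $x$.

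The monodromy of $\Delta_1$ on $H^2(B_u,\mathbb Z_\lambda(1))$ is congruent to $1$ modulo $\lambda$. If a power of such a matrix fixes a vector, then the matrix itself fixes it, as one sees by taking logarithms. So $\alpha_\lambda$ descends to $\Delta_1$.

By (b) and Lemma 4.1, $\alpha$ then takes the same value at all $K$-points of each fibre of $\Gamma_1\to\Delta_1$. It is therefore the pullback of a horizontal section on $\Delta_1$, namely its normalized trace. Since $\Gamma_1$ meets $\Omega'$, this section agrees with $\xi$ at a $K$-point. ∎

## 5. Transferring classes across an isomorphism of Hodge structures

Let $C$ be a smooth connected complex algebraic curve. Let $\mathbb V$ be a polarized rational variation of Hodge structure on $C$, of types $(1,-1)$, $(0,0)$, $(-1,1)$, with $h^{1,-1}=1$ and non-constant period map. The next lemma is Green's density argument [Vo, Prop. 5.20].

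**Lemma 5.1.** *There are finitely many rational Hodge classes in fibres of $\mathbb V$ that are contained in no proper complex local subsystem of $\mathbb V_{\mathbb C}$.*

*Proof.* Trivialize $\mathbb V$ on a disc, with fibre $V$, and let $\omega(t)$ span $F^1$. Choose $t_0$ with $\omega'(t_0)\notin\mathbb C\omega(t_0)$. Since $\omega'(t_0)\in F^0$, there is a real vector $v_0$ of type $(0,0)$ at $t_0$ with $\langle v_0,\omega'(t_0)\rangle\ne0$.

Thus $\langle v_0,\omega(t)\rangle$ has a simple zero. By Rouché's theorem, $\langle v,\omega(t)\rangle$ has a zero for every real $v$ near $v_0$. At that zero, $v$ has type $(0,0)$. Choose a rational basis of $V$ near $v_0$. ∎

Fix a field isomorphism $\mathbb C\cong K$. Suppose we are given embeddings of variations
$$\mathbb V\hookrightarrow R^2f_*\mathbb Q(1),\qquad \mathbb V\hookrightarrow R^2g_*\mathbb Q(1),$$
where $f:Y\to C$ is smooth projective with connected fibres and $g:B\to C$ is an abelian scheme.

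By Deligne's Riemann–Hilbert correspondence, $\mathbb V$ gives an algebraic bundle $\mathcal V$ with regular connection, embedded in both de Rham bundles. We regard all these algebraic objects as defined over $K$. The two maps $o$ restrict to the same projection from $\mathcal V$ onto the line bundle $\mathcal V/F^0\mathcal V$.

**Theorem 5.2.** *For every $u\in C(K)$, either $P(B_u)\cap\mathcal V_u\subset P(Y_u)$, or $P(Y_u)\cap\mathcal V_u$ spans $\mathcal V_u$ over $K$.*

*Proof.* We may replace $C$ by an étale neighbourhood of $u$. So assume that $f$ and $g$ are prepared and that $B[\lambda]$ is constant. Assume also that the first basis vector of $R^2g_*\mathcal O$ generates $\mathcal V/F^0\mathcal V$. For a section $\xi$ of $\mathcal V$, we can then regard $o(\xi)$ as a function.

Define sheaves of $\mathbb Q$-vector spaces on $C^{\rm an}$ by
$$\mathcal L=\mathcal P_B\cap\mathcal V,\qquad\mathcal N=\mathcal L\cap\mathcal P_Y.$$

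**Step 1.** *If $\Omega$ is connected and $\xi\in\mathcal L(\Omega)\setminus\mathcal N(\Omega)$, then $o(\xi)$ is a unit on $\Omega$.*

Otherwise it vanishes at a $K$-point $w$. By (2.2), $\xi(w)$ is a rational divisor class on $B_w$, hence a rational Hodge class in $\mathbb V_w$. By the Lefschetz $(1,1)$ theorem, it is a rational divisor class on $Y_w$. Corollary 3.3 then gives $\xi\in\mathcal N(\Omega)$, a contradiction.

**Step 2.** *A germ $\xi$ of $\mathcal L$ that is not in $\mathcal N$ extends to every tree $\Delta$ containing its base point.*

There is a largest connected open set $\Omega\subset\Delta$ to which $\xi$ extends, because intersections of connected subsets of $\Delta$ are connected. By Step 1, $h=\log|o(\xi)|$ is the logarithm of the absolute value of a unit, so it is harmonic on $\Omega$ [Th]. Thus it is piecewise affine, its outgoing slopes at each point sum to zero, and it satisfies the minimum principle.

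Proposition 4.2 and the maximality of $\Omega$ give:

$(*)$ If $h$ is bounded above on a connected open set $\Omega_1\subset\Omega$, then the closure of $\Omega_1$ in $\Delta$ lies in $\Omega$.

Suppose that $\Omega\ne\Delta$, and let $x\in\Delta$ be a boundary point of $\Omega$. By Proposition 4.2, $x$ is not a $K$-point. Choose an arc $[x',x)$ in $\Omega$ ending at $x$. By the local structure of smooth curves, after shortening the arc it has finite length, and every branch leaving its interior is an open disc contained in $\Delta$.

Let $D$ be such a disc, attached at $y$. We claim that the slope of $h$ from $y$ into $D$ is non-negative. If not, let $\Omega_1$ be a component of the nonempty open set
$$\{w\in D\cap\Omega: h(w)<h(y)\}.$$
Its closure lies in the compact set $D\cup\{y\}$, and by $(*)$ it lies in $\Omega$. On the boundary of $\Omega_1$ we have $h=h(y)$. So $h$ attains a strictly smaller minimum inside $\Omega_1$, contrary to the minimum principle.

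Since outgoing slopes sum to zero, the claim shows that $h$ is concave along $[x',x)$. The arc has finite length, so $h$ is bounded above on it. Apply $(*)$ to the component of a sublevel set of $h$ that contains the arc. This gives $x\in\Omega$, a contradiction.

**Step 3.** Suppose that the first alternative of the theorem fails, so that $\mathcal L_u\ne\mathcal N_u$.

Let $\Delta$ be any tree containing a point $x$ with $\mathcal L_x\ne\mathcal N_x$. The complement of a proper subspace spans a vector space. So Step 2 gives $\mathcal L(\Delta)=\mathcal L_x$. Corollary 3.3 then gives $\mathcal N(\Delta)=\mathcal N_x$, and shows that $\mathcal L_y\ne\mathcal N_y$ for every $y\in\Delta$.

Since $C^{\rm an}$ is connected, the stalks differ everywhere. It follows that $\mathcal N$ is constant on every tree. Its sections generate an analytic subbundle $\mathcal W\subset\mathcal V^{\rm an}$ stable under the connection.

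We show that $\mathcal W$ is algebraic. Let $\bar C$ be the smooth compactification of $C$. The complex local monodromy at each puncture is quasi-unipotent and congruent to $1$ modulo $\lambda$, hence unipotent. So Deligne's extension $\bar{\mathcal V}$ has nilpotent residues.

By the $p$-adic Fuchs theorem [Ke, Ch. 13], on a small $p$-adic disc around a puncture the connection has the form $d+N\,dt/t$, with $N$ constant and nilpotent. Comparing Laurent coefficients shows that every horizontal section on the punctured disc is a constant vector in $\ker N$.

The punctured disc is a tree, so such sections generate $\mathcal W$ on it. Thus $\mathcal W$ extends to a subbundle of $\bar{\mathcal V}^{\rm an}$, and is algebraic by GAGA.

Over $\mathbb C$, the bundle $\mathcal W$ now defines a complex local subsystem of $\mathbb V_{\mathbb C}$. It contains every rational Hodge class in every fibre, since each such class is a divisor class on both $B$ and $Y$. By Lemma 5.1, $\mathcal W=\mathcal V$. Hence $\mathcal N_u$ spans $\mathcal V_u$. ∎

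## 6. Proof of Theorem A

### Special endomorphisms

We recall the following from [MP2], [KM] and [AGHM, §§4.2–4.3]. It holds for every $p$.

Let $V'$ be the rational quadratic space of an even unimodular lattice of signature $(n,2)$, with $n$ large. For sufficiently small level, hyperspecial at $p$, the Shimura variety of $\operatorname{GSpin}(V')$ has a smooth model $\mathscr S$ over $\mathbb Z_{(p)}$. This model carries the Kuga–Satake abelian scheme $A$ and is finite over a Siegel moduli scheme.

The Betti, $\ell$-adic, de Rham and crystalline realizations of $V'$ embed compatibly in the endomorphisms of the corresponding realizations of $A$. A rational endomorphism is *special* if its realizations lie in those of $V'$. On a connected base, this can be checked at one geometric point. Write $L(\bar s)$ for the $\mathbb Q$-space of special endomorphisms at a geometric point $\bar s$.

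The next result is Madapusi Pera's Tate theorem [MP1, KM]. We recall a deduction valid for all $p$, in the case we need.

**Proposition 6.1.** *Let $s\in\mathscr S(k_0)$, with $k_0$ finitely generated of characteristic $p$. Suppose that some $e\in L(\bar s)$ has $e^2\in\mathbb Q^\times$. Then $L(\bar s)\otimes\mathbb Q_\ell$ is the space of Tate classes in $V'_{\ell,\bar s}$, for all $\ell\ne p$.*

*Proof.* First let $k_0$ be finite. Let $I$ be the group of self-quasi-isogenies of $A_{\bar s}$ preserving the tensors that define $\operatorname{GSpin}$. By Tate's theorem with additional structures [KMS, §2], $I_{\mathbb Q_\ell}$ is the centralizer in $\operatorname{GSpin}$ of a sufficiently divisible power of Frobenius.

For $x\in\operatorname{Lie}I$, the commutator $[x,e]$ is special. If $v$ is a Tate class orthogonal to $e$, then $ve\in\operatorname{Lie}I\otimes\mathbb Q_\ell$ and $[ve,e]=2e^2v$. This proves the finite case.

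In general, enlarge $k_0$ and spread out $s$ and all endomorphisms of $A_{\bar s}$ over a smooth connected variety over a finite field. At a closed point $z$ we have
$$L(\bar s)=\operatorname{End}(A_{\bar s})_{\mathbb Q}\cap L(\bar z).$$
A Tate class at $s$ lies in $L(\bar z)\otimes\mathbb Q_\ell$ by the finite case. It lies in $\operatorname{End}(A_{\bar s})\otimes\mathbb Q_\ell$ by the theorem of Zarhin and Mori [MB, XII]. Intersections commute with extension of scalars. ∎

### The Kuga–Satake families

Spread out the lifting in Theorem A over a finitely generated domain. Let $F$ be its fraction field, $X/F$ the generic fibre, and $s$ the point giving $X_0$. Choose $F\subset\mathbb C$ so that $X_{\mathbb C}$ has moving periods.

Every finitely generated extension of $F$ has a discrete valuation centred at $s$ with finitely generated residue field. To find one, take a proper model of the extension, blow up the closure of a point above $s$, and normalize. We may therefore enlarge $F$ freely before choosing such a valuation.

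Restrict the family in the definition to a general curve through the given point. We obtain $f:Y\to C$ and $u\in C(\mathbb C)$ with
$$Y_u=X_{\mathbb C},\qquad R^2f_*\mathbb Q(1)=\bigoplus_i\mathbb V_i,$$
where each $\mathbb V_i$ is as in §5.

Fix a summand $\mathbb V$. Add a nonzero constant positive definite space $\Lambda$ of type $(0,0)$, chosen so that the fibre $V'$ of $\mathbb V\oplus\Lambda$ contains an even unimodular lattice. This is possible by the classification of rational quadratic forms.

After a finite étale cover of $C$, the period map lifts to the Shimura variety of $\operatorname{GSpin}(V')$. It is algebraic by Borel's theorem. Pull back $A$ to $C$, and put $B=A\times_CA^\vee$, with structure map $g$. The Poincaré class gives embeddings
$$\mathbb V\oplus\Lambda\subset\underline{\operatorname{End}}(H_1(A))\subset R^2g_*\mathbb Q(1).$$
Do this for every summand. Enlarge $F$ so that $C$, $u$, $Y$, the isomorphism $Y_u\cong X$, the period maps, and the endomorphisms in $\Lambda$ are defined over $F$.

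### Galois equivariance

Choose Hodge classes as in Lemma 5.1. Each is a rational divisor class on a fibre of $Y$ and on the corresponding fibre of $B$. Enlarge $F$ so that these finitely many points and divisors are defined over $F$.

Embed $\mathbb V_\ell$ diagonally in $R^2f_*\mathbb Q_\ell(1)\oplus R^2g_*\mathbb Q_\ell(1)$ on $C_{\bar F}$. It is the smallest lisse subsheaf containing the chosen pairs of divisor classes, since their parallel transports span a fibre. It is therefore stable under $\operatorname{Gal}(\bar F/F)$.

Taking the fibre at $u$, we see that $V_\ell:=\mathbb V_{\ell,u}$ is a Galois subrepresentation of both $H^2(X_{\bar F},\mathbb Q_\ell(1))$ and $H^2(B_{u,\bar F},\mathbb Q_\ell(1))$. The two actions on it agree.

### Counting divisors

Choose a valuation $v$ of $F$ centred at $s$ as above. Let $K$ be the completed algebraic closure of $F_v$, with residue field $k$. Both $K$ and $\mathbb C$ are algebraically closed with transcendence degree the continuum over $F$. Choose an $F$-isomorphism $\mathbb C\cong K$.

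The completion of the given lifting over $\mathcal O_K$ is a smooth proper formal scheme $\mathfrak X$, since its special fibre is a scheme. Its rigid generic fibre is $X_K^{\rm an}$: by Chow's lemma [RG, §5.7], a blow-up in the special fibre reduces this to the projective case.

Also, $F_v$ lies in a complete discretely valued subfield of $K$ with residue field $k$. To construct one, adjoin compatible $p$-power roots of lifts of a $p$-basis, take the maximal unramified extension, and complete. So Lemma 2.1 applies to $\mathfrak X$.

Inertia at $v$ acts trivially on $H^2(X_{\bar F},\mathbb Q_\ell(1))$. By Galois equivariance, it acts trivially on $V_\ell\oplus\Lambda$. It therefore acts on the Tate module of $A_u$ through the kernel of $\operatorname{GSpin}\to\operatorname{SO}$, that is, by scalars. This action is quasi-unipotent, hence finite.

After a finite extension of $F$, the Néron–Ogg–Shafarevich criterion gives good reduction for $A_u$. Since $\mathscr S$ is finite over the Siegel scheme, the corresponding point extends to $\mathscr S$. The elements of $\Lambda$ specialize to special endomorphisms.

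Let $t(\mathbb V)$ be the dimension of the space of Tate classes in $V_\ell$ for the Galois group of the residue field of $v$. By Proposition 6.1, the special endomorphisms of the geometric reduction of $A_u$ that are orthogonal to $\Lambda$ form a $\mathbb Q$-space of dimension $t(\mathbb V)$.

For such an endomorphism $x$, pull back the Poincaré class by $x\times1$. This gives a rational divisor class on the reduction of $B_u$. Its crystalline class is the realization of $x$, which lies in $\mathcal V_u$ and determines $x$. Lemma 2.1, applied to $B_u$, gives
$$\dim_{\mathbb Q}\big(P(B_u)\cap\mathcal V_u\big)\ge t(\mathbb V).$$
Since $t(\mathbb V)\le\operatorname{rank}\mathbb V$, either alternative in Theorem 5.2 now gives
$$\dim_{\mathbb Q}\big(P(X_K)\cap\mathcal V_u\big)\ge t(\mathbb V).$$

Sum over the summands and apply Lemma 2.1 to $\mathfrak X$:
$$\operatorname{rank}\operatorname{NS}(\mathfrak X_k)\ \ge\ \dim_{\mathbb Q}P(X_K)\ \ge\ \sum_it(\mathbb V_i).$$
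By smooth proper base change, the right side is the dimension of the space of Tate classes in $H^2(\mathfrak X_k,\mathbb Q_\ell(1))$. The cycle map embeds $\operatorname{NS}(\mathfrak X_k)\otimes\mathbb Q_\ell$ into that space, so it is onto. The conjecture is unchanged by finitely generated field extensions, so it holds for $X_0$. ∎

## 7. Proof of Corollary B

For (1), apply Theorem A over the local rings of $M$.

For (4), the polarized deformations of the generic fibre have dimension $b_2-3>0$ and occur in an algebraic family [An, §3]. By local Torelli, the periods move.

For (2) and (3) we use the following consequence of Theorem A.

**Proposition 7.1.** *Let $M$ be an integral scheme, flat and of finite type over $\mathbb Z$. Let $\mathcal X\to M$ be a flat projective family of surfaces whose generic fibre is smooth and has moving periods. If a geometric fibre in characteristic $p$ has at most rational double points, then its smooth projective models satisfy the Tate conjecture.*

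*Proof.* Pull back to a complete discrete valuation ring with algebraically closed residue field that dominates the relevant local ring of $M$. After a finite extension, the family has a simultaneous resolution by a smooth proper algebraic space [Ar2]. Its closed fibre is a smooth proper surface, hence projective. Apply Theorem A and the birational invariance of the conjecture for surfaces. ∎

Let $M_0$ be the scheme of nonsingular Weierstrass equations over $\mathbb Z$. It is an open subscheme of $\mathbb A^5_{\mathbb Z}$.

*Proof of (2).* Let $E$ be the base curve of genus one. Height one means that the fundamental line bundle $L$ of the elliptic surface has degree one. So $L=\mathcal O(O)$ for a rational point $O$.

Since $H^1(E,L^i)=0$ for $i>0$, the minimal Weierstrass model has a global equation
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in H^0(E,L^i).$$
By the same vanishing, such data are parametrized by a vector bundle $M$ over $M_0$.

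The generic member is a smooth elliptic surface with $p_g=q=1$. Its periods move; in fact the period map is dominant [EGW]. Minimal Weierstrass models have only rational double points in every characteristic. Proposition 7.1 gives the Tate conjecture for the elliptic surface.

By the work of Artin–Tate, Milne and Kato–Trihan [KT], this implies the equality of analytic and algebraic rank, the finiteness of the Tate–Shafarevich group, and the leading coefficient formula. ∎

*Proof of (3).* The direct image of $\mathcal O(D_0)$ under $E^{(2)}\to E$ is a stable bundle $\mathcal E$ of rank two and degree one. For $i=1,2$, the direct image of $\mathcal M^i$ is $(\operatorname{Sym}^{3i}\mathcal E)(-iO)$, and its higher direct images vanish.

This bundle is a quotient of $\mathcal E^{\otimes3i}(-iO)$. Tensor products of semistable bundles on an elliptic curve are semistable in every characteristic, so the latter bundle is semistable of slope $i/2>0$. Hence $\mathcal M^i$ has no higher cohomology. The pairs $(a,b)$ are therefore parametrized by a vector bundle $M$ over $M_0$.

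In characteristic zero, completing the square identifies the general member with the general surface with $p_g=q=1$ and $K^2=2$. The monodromy is infinite by [LL, Theorem 1.2], so the periods move. Apply Proposition 7.1. ∎

## References

* [AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).
* [AK] A. Altman, S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. 35 (1980); part II, Amer. J. Math. 101 (1979).
* [An] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. 305 (1996).
* [Ar1] M. Artin, *Algebraization of formal moduli I*, in Global Analysis, 1969.
* [Ar2] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974).
* [ASD] M. Artin, H. P. F. Swinnerton-Dyer, *The Shafarevich–Tate conjecture for pencils of elliptic curves on K3 surfaces*, Invent. Math. 20 (1973).
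* [Be1] V. Berkovich, *Spectral Theory and Analytic Geometry over Non-Archimedean Fields*, AMS, 1990.
* [Be2] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
* [Ben] O. Benoist, *Le théorème de Bertini en famille*, Bull. Soc. Math. France 139 (2011).
* [BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).
* [BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).
* [Ch] F. Charles, *The Tate conjecture for K3 surfaces over finite fields*, Invent. Math. 194 (2013).
* [EGW] P. Engel, F. Greer, A. Ward, *Periods of elliptic surfaces with $p_g=q=1$*, Forum Math. Sigma 12 (2024).
* [FHL] L. Fu, X. Huang, Z. Li, *Supersingular Tate conjecture for irreducible symplectic varieties of known types: I*, arXiv:2609.38801.
* [GY] H. Guo, Z. Yang, *The Tate conjecture for surfaces of geometric genus one—embracing singularities*, arXiv:2501.18541.
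* [He] B. Heuer, *Line bundles on rigid spaces in the v-topology*, arXiv:2012.07918.
* [HYZ] P. Hamacher, Z. Yang, X. Zhao, *On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics*, arXiv:2207.11904.
* [Ke] K. Kedlaya, *p-adic Differential Equations*, Cambridge, 2010.
* [KM] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma 4 (2016).
* [KMS] M. Kisin, K. Madapusi Pera, S. W. Shin, *Honda–Tate theory for Shimura varieties*, Duke Math. J. 171 (2022).
* [KT] K. Kato, F. Trihan, *On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$*, Invent. Math. 153 (2003).
* [Li] S. Li, *On rigid varieties with projective reduction*, J. Algebraic Geom. 29 (2020).
* [LL] P. Lewis, C. Lyons, *Some results on surfaces with $p_g=q=1$ and $K^2=2$*, arXiv:1508.01863.
* [Lü] W. Lütkebohmert, *Rigid Geometry of Curves and Their Jacobians*, Springer, 2016.
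* [MB] L. Moret-Bailly, *Pinceaux de variétés abéliennes*, Astérisque 129 (1985).
* [Mo] B. Moonen, *On the Tate and Mumford–Tate conjectures in codimension 1 for varieties with $h^{2,0}=1$*, Duke Math. J. 166 (2017).
* [Mor] M. Morrow, *A variational Tate conjecture in crystalline cohomology*, J. Eur. Math. Soc. 21 (2019).
* [MP1] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).
* [MP2] K. Madapusi Pera, *Integral canonical models for spin Shimura varieties*, Compos. Math. 152 (2016).
* [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
* [Te1] M. Temkin, *On local properties of non-Archimedean analytic spaces*, Math. Ann. 318 (2000).
* [Te2] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case*, Duke Math. J. 161 (2012).
* [Th] A. Thuillier, *Théorie du potentiel sur les courbes en géométrie analytique non archimédienne*, thesis, Rennes, 2005.
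* [Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge, 2003.
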